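\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{conv}[thm]{Convention}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{ex}[thm]{Example}
\newtheorem{setup}[thm]{Setup}
\newtheorem{claim}{Claim}
\numberwithin{equation}{thm}
\def\A{\mathrm{A}}
\def\D{\mathrm{D}}
\def\add{\operatorname{\mathsf{add}}}
\def\C{\mathcal{C}}
\def\Cl{\operatorname{Cl}}
\def\cm{\mathsf{CM}}
\def\cmp{\mathsf{CM}_{+}}
\def\cmz{\mathsf{CM}_{0}}
\def\E{\mathcal{E}}
\def\End{\operatorname{End}}
\def\Ext{\operatorname{Ext}}
\def\H{\mathrm{H}}
\def\Hom{\operatorname{Hom}}
\def\hb{\overline{\operatorname{Hom}}}
\def\kos{/\!\!/}
\def\m{\mathfrak{m}}
\def\n{\mathfrak{n}}
\def\OO{\mathcal{O}}
\def\ord{\operatorname{ord}}
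\def\p{\mathfrak{p}}
\def\PP{\mathfrak{P}}
\def\Pic{\operatorname{Pic}}
\def\rr{\mathfrak{r}}
\def\sing{\operatorname{Sing}}
\def\spec{\operatorname{Spec}}
\def\T{\mathcal{T}}
\def\U{\mathcal{U}}

\begin{document}
\title{Gorenstein local rings of finite $\cmp$-representation type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{13C14, 13C60, 13H10, 16G60}
\keywords{Gorenstein ring, hypersurface, maximal Cohen--Macaulay module, punctured spectrum, representation type, singularity category}
\begin{abstract}
Let $R$ be a complete Gorenstein local ring with a non-isolated singularity. Kobayashi, Lyle and Takahashi conjectured that $R$ has countable Cohen--Macaulay representation type if and only if all but finitely many indecomposable maximal Cohen--Macaulay $R$-modules are locally free on the punctured spectrum. We prove this in every dimension and every characteristic. The ``only if'' part requires an uncountable residue field, and is false otherwise. We also prove the folklore conjecture that a Gorenstein local ring of countable type with uncountable residue field is a hypersurface. When the residue field is perfect or has characteristic other than two, we find the equations of the rings in question: they are forms of the singularities $(\A_\infty)$ and $(\D_\infty)$.
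\end{abstract}
\maketitle

\section{Introduction}

A Gorenstein local ring with few maximal Cohen--Macaulay modules is expected to be a hypersurface of a very special shape. For finite $\cm$-representation type, the first half of this expectation is a theorem of Herzog \cite{He}. The second half was established by Buchweitz, Greuel and Schreyer \cite{BGS}. They showed in addition that, over an uncountable algebraically closed field of characteristic not two, allowing countably many indecomposable modules adds just two complete hypersurfaces in each positive dimension, the non-isolated singularities $(\A_\infty)$ and $(\D_\infty)$. The analogue of Herzog's theorem for countable type has remained a folklore conjecture; see \cite[Conjecture 3.4]{KLT}.

Araya, Iima and Takahashi \cite{AIT} observed that $(\A_\infty)$ and $(\D_\infty)$ have \emph{finite $\cmp$-representation type}: only finitely many of their indecomposable maximal Cohen--Macaulay modules fail to be locally free on the punctured spectrum. Kobayashi, Lyle and Takahashi studied this condition systematically and proposed the following.

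\begin{conj}[{\cite[Conjecture 1.1]{KLT}}]\label{conj}
A complete Gorenstein local ring with a non-isolated singularity has finite $\cmp$-representation type if and only if it has countable $\cm$-representation type.
\end{conj}

Their main theorem \cite[Theorem 6.1]{KLT} treats dimension one. It says that such a ring has finite $\cmp$-representation type exactly when it is $S/(x^2)$ or $S/(x^2y)$, with $x,y$ a regular system of parameters of a regular local ring $S$. In dimension two they showed that finite $\cmp$-representation type forces a hypersurface, and found the equation when the multiplicity is two and the residue field is algebraically closed of characteristic zero \cite[Section 7]{KLT}. Mifune and Takahashi \cite{MT} later studied a related finiteness condition on a Verdier quotient of the singularity category. On the side of countable type, the folklore conjecture was known for complete intersections by Avramov and Iyengar \cite{AI}, and in some graded cases by Stone \cite{St}. Svoray \cite{Sv} has recently given a version of the classification of \cite{BGS} which includes hypersurfaces of mixed characteristic.

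This paper settles both conjectures. We describe the results section by section. After the preliminaries of Section \ref{pre}, we prove the folklore conjecture in Section \ref{cou}. It is enough to count the modules that are locally free on the punctured spectrum, which form the category $\cmz(R)$.

\begin{thm}[Theorem \ref{hyp}]
Let $R$ be a Gorenstein local ring with uncountable residue field. If $R$ has countable $\cmz$-representation type, then $R$ is a hypersurface.
\end{thm}

In the setting of \cite{BGS}, it follows that a Gorenstein isolated singularity of countable type has finite type (Corollary \ref{hl}). This answers, for these rings, a question of Huneke and Leuschke \cite{HL}.

Section \ref{ser} introduces \emph{serial} objects of the singularity category, and shows that one such object determines all the other objects. In Section \ref{equ} we produce a serial object from either condition of Conjecture \ref{conj}. This leads to the next two theorems.

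\begin{thm}[Theorem \ref{fin}]
Let $R$ be a Gorenstein local ring with a non-isolated singularity and of finite $\cmp$-representation type. Then $R$ is a hypersurface of countable $\cm$-representation type. Moreover, $\cmp(\widehat R)$ contains at most two indecomposable modules up to isomorphism, and $\dim\cm(\widehat R)\le1$ in the sense of \cite{DT}.
\end{thm}

Nothing is assumed here about the residue field. The theorem answers \cite[Question 3.6]{KLT}, and also \cite[Question 3.8]{KLT} for complete Gorenstein rings with non-isolated singularities.

\begin{thm}[Theorem \ref{main}]
Let $R$ be a complete Gorenstein local ring with a non-isolated singularity and uncountable residue field. The following are equivalent.
\begin{enumerate}[\rm(1)]
\item $R$ has finite $\cmp$-representation type.
\item $R$ has countable $\cm$-representation type.
\item $R$ has countable $\cmz$-representation type.
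\end{enumerate}
\end{thm}

Over every countable field the implication $(2)\Rightarrow(1)$ fails (Example \ref{cex}), so the hypothesis on the residue field cannot be removed.

In Section \ref{cla} we extend the one-dimensional classification of \cite{KLT} to all dimensions. Mixed characteristic is allowed.

\begin{thm}[Theorem \ref{class}]
Let $R$ be a complete Gorenstein local ring of dimension $d$ with a non-isolated singularity, whose residue field has characteristic not two. Then $R$ has finite $\cmp$-representation type if and only if it is isomorphic to
$$
S/(u_1x_1^2+u_2x_2^2+\cdots+u_dx_d^2)\quad\text{or}\quad S/(x_0x_1^2+u_2x_2^2+\cdots+u_dx_d^2),
$$
where $x_0,\dots,x_d$ is a regular system of parameters of a complete regular local ring $S$ and the $u_i$ are units.
\end{thm}

Theorem \ref{class} also covers perfect residue fields of characteristic two. For imperfect residue fields of characteristic two the preceding theorems apply, but we do not determine the equations.

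\section{Preliminaries}\label{pre}

Here we fix notation and collect the known results that we use.

\begin{conv}
Throughout, $(R,\m,k)$ is a Gorenstein local ring of dimension $d$. We write $D$ for Matlis duality and $\ell$ for length. ``Countable'' includes ``finite''. The ring $R$ is a \emph{hypersurface} if its embedding dimension is at most $d+1$. Modules over noncommutative rings are right modules unless we say otherwise.
\end{conv}

\begin{dfn}
Let $\cm(R)$ be the category of finitely generated maximal Cohen--Macaulay $R$-modules. Those that are locally free on the punctured spectrum form $\cmz(R)$, and the others form $\cmp(R)$. For $\mathsf X\in\{\cm,\cmz,\cmp\}$, the ring $R$ has \emph{finite} (\emph{countable}) \emph{$\mathsf X$-representation type} if the set of isomorphism classes of indecomposable modules in $\mathsf X(R)$ is finite (countable).
\end{dfn}

Let $\T=\T(R)$ be the singularity category of $R$; an unadorned $\Hom$ or $\End$ is taken in $\T$. By \cite{Bu}, $\T$ is equivalent to the stable category of $\cm(R)$. Its morphism modules are finitely generated and commute with localization and completion. For finitely generated modules $M,N$ one has $\Ext_R^n(M,N)=\Hom(M,N[n])$ when $n>d$. If $R$ is henselian, then $\T$ is a Krull--Schmidt category, whose indecomposable objects are the nonfree indecomposable modules in $\cm(R)$. If $R=S/(f)$ with $S$ regular and $f\ne0$, then $\T$ is the homotopy category of matrix factorizations of $f$, and $X[2]\cong X$ for all $X$; see \cite{Ei}.

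The support of $\End(X)$ is the nonfree locus of the maximal Cohen--Macaulay module representing $X$. Hence $\cmz(R)$ corresponds to the thick subcategory $\T_0$ of objects $X$ with $\ell\End(X)<\infty$. For $a\in R$ we put $X\kos a=X\otimes_RK(a)$, where $K(a)$ is the Koszul complex. This is a functorial cone of $a:X\to X$, and its identity morphism is killed by $a$.

\begin{thm}\label{facts}
Let $R$ be complete, and put $\E=\Ext_R^*(k,k)$.
\begin{enumerate}[\rm(1)]
\item \textup{(Auslander--Reiten duality; see \cite[Lemma 3.10]{Yo}.)} There are isomorphisms $D\Hom(A,Y)\cong\Hom(Y,A[d-1])$, natural in $A\in\T_0$ and $Y\in\T$.
\item \textup{(\cite[Proposition 5.12]{AB}; see also \cite{HW}.)} If $R$ is a hypersurface and $X,Y\in\T$ satisfy $\Hom(X,Y[n])=0$ for all $n$, then $X=0$ or $Y=0$.
\item \textup{(\cite[Section 10.2]{Av2}.)} The algebra $\E$ is the enveloping algebra of a graded Lie algebra $\pi$, and $\dim_k\pi^2$ is the number of relations in a minimal Cohen presentation of $R$. By the Poincar\'e--Birkhoff--Witt theorem, $\E$ is a free left module over the enveloping algebra $\E'$ of $\pi^{\rm even}$. The ring $\E'$ is a domain, in which the ordered monomials in a basis of $\pi^2$ are linearly independent. If $R$ is a complete intersection, then $\E'$ is the polynomial ring on $\pi^2$ and is central in $\E$.
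\item \textup{(Gulliksen; see \cite[Theorem 8.1.2]{Av2}.)} If $\dim_k\E^n$ is bounded by a polynomial in $n$, then $R$ is a complete intersection.
\end{enumerate}
\end{thm}

The next lemma is standard; for the statement on completion compare \cite{DKLO}.

\begin{lem}\label{asc}
\begin{enumerate}[\rm(1)]
\item Every object of $\T_0(\widehat R)$ is a direct summand of $\widehat A$ for some $A\in\T_0(R)$.
\item Countable $\cmz$-representation type passes from $R$ to $\widehat R$. If $R$ is complete, it also passes to the strict henselization $R^{\rm sh}$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $M\in\cmz(\widehat R)$, and choose a system of parameters $x_1,\dots,x_d$ of $R$ killing $\End(M)$. Then $M$ is a summand in $\T(\widehat R)$ of $M\kos x_1\kos\cdots\kos x_d\cong M/(x_1,\dots,x_d)M$, which is an $R$-module of finite length.

(2) The first assertion follows from (1) and the Krull--Schmidt property. Let $R$ be complete and $M\in\cmz(R^{\rm sh})$. Then $M\cong R^{\rm sh}\otimes_{R'}M'$ for a finite \'etale local $R$-algebra $R'$ and some $M'\in\cmz(R')$. As an $R$-module, $M'$ lies in $\cmz(R)$. Since $R'$ is separable over $R$, the $R'$-module $M'$ is a summand of $R'\otimes_RM'$. Thus $M$ is a summand of $R^{\rm sh}\otimes_RM'$, and the Krull--Schmidt property applies again.
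\end{proof}

Call a subset of a finite-dimensional $k$-vector space $W$ \emph{thin} if it lies in a proper Zariski-closed subset of $W\otimes_k\overline k$.

\begin{lem}\label{thin}
If $k$ is uncountable, then $W$ is not a countable union of thin subsets.
\end{lem}

\begin{proof}
Countably many nonzero polynomials have their coefficients in a countable subfield $k_0$ of $\overline k$. As $k$ is uncountable, some point of $W$ has coordinates algebraically independent over $k_0$. None of the polynomials vanishes there.
\end{proof}

\section{Gorenstein rings of countable representation type}\label{cou}

Our aim in this section is the following theorem.

\begin{thm}\label{hyp}
If $k$ is uncountable and $R$ has countable $\cmz$-representation type, then $R$ is a hypersurface.
\end{thm}

Completion and strict henselization preserve dimension, embedding dimension and the Gorenstein property. By Lemma \ref{asc} we may therefore work in the following situation.

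\begin{setup}\label{set1}
The ring $R$ is complete, $k$ is uncountable and separably closed, and $\T_0$ has only countably many isomorphism classes of objects.
\end{setup}

\subsection{Dimension different from two}

We compare the number of morphisms $k\to k[n]$ with the number of their cones. Related questions for abstract triangulated categories are studied in \cite{BPP}. Put $s_n=\dim_k\Hom(k,k[n])$.

\begin{lem}\label{count}
In Setup \ref{set1}, one has $s_n\le s_{1-n}+2s_0$ for every $n\in\mathbb Z$.
\end{lem}

\begin{proof}
Put $W=\Hom(k,k[n])$. For $C\in\T_0$, let $W_C$ be the set of $\xi\in W$ which fit into an exact triangle
\begin{equation}\label{tri}
k[n-1]\to C\xrightarrow{p}k\xrightarrow{\xi}k[n].
\end{equation}
Countably many sets $W_C$ cover $W$. By Lemma \ref{thin} we can fix $C$ such that $W_C$ is not thin, and in particular is nonempty. Put $P=\Hom(C,k)$. Applying $\Hom(-,k)$ to \eqref{tri} gives $\dim_kP\le s_0+s_{1-n}$.

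Composition is a bilinear map of $k$-vector spaces $W\times P\to\Hom(C,k[n])$. Extend it to $\overline k$, and consider the locally closed set
$$
Z=\{(\xi,p)\in W_{\overline k}\times P_{\overline k}\mid\xi p=0\ \text{ and }\ \dim\{\eta\in W_{\overline k}\mid\eta p=0\}\le s_0\}.
$$
Projecting to the second factor, we get $\dim Z\le\dim_kP+s_0$. In a triangle \eqref{tri}, every $\eta\in W$ with $\eta p=0$ belongs to $\End(k[n])\xi$, so $(\xi,p)\in Z$. Hence $W_C$ lies in the image of $Z$ under the first projection. As $W_C$ is not thin, $s_n\le\dim Z\le s_{1-n}+2s_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hyp} for $d\ne2$]
Theorem \ref{facts}(1) gives $s_{1-n}=s_{n+d-2}$. Applying Lemma \ref{count} to both $n$ and $1-n$, we obtain
$$
|s_{n+d-2}-s_n|\le2s_0\quad\text{for all }n.
$$
Since $d\ne2$, the numbers $s_n$ grow at most linearly. By Theorem \ref{facts}(4), $R$ is a complete intersection.

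Suppose that its codimension $\dim_k\pi^2$ is at least two. For $0\ne\chi\in\pi^2$, take a triangle $C_\chi\to k\xrightarrow{\chi}k[2]\to C_\chi[1]$. As $\chi$ is a central nonzerodivisor of $\E$, there is an isomorphism of left $\E$-modules
$$
\textstyle\bigoplus_{n>d+2}\Hom(C_\chi,k[n])\cong(\E/\E\chi)^{>d+2}.
$$
The right-hand side is a nonzero submodule of a free module over the domain $\E'/(\chi)$, so its annihilator in $\E'$ is $(\chi)$. Thus $C_\chi\in\T_0$ determines the line $k\chi$. There are uncountably many such lines, a contradiction.
\end{proof}

\subsection{Dimension two}

For $d=2$ the inequality of Lemma \ref{count} is vacuous. We use line bundles on $U=\spec R\setminus\{\m\}$ instead, adapting the classical relation between class groups and rational surface singularities \cite{Li} to rings that need not be normal.

\begin{proof}[Proof of Theorem \ref{hyp} for $d=2$]
A line bundle on $U$ is the restriction of a finitely generated module, and hence of the double dual of that module, which lies in $\cmz(R)$. So $\Pic U$ is countable.

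We first show that $R$ is reduced. If not, there is a minimal prime $\p$ such that $R_\p$ is not a field. The ideal $I=(0:\p)$ is nonzero and contained in $\p$, so $I^2=0$. As $R/I$ embeds in a finite free module and $\H^0(U,\OO_U)=R$, the ring $B=\H^0(U,\OO_U/\widetilde I)$ is finite over $R$. There is an exact sequence
$$
B^\times\xrightarrow{\delta'}\H^1(U,\widetilde I)\to\Pic U.
$$
The middle term is a $B$-module. Computing with \v Cech cocycles gives $\delta'(b)=b^{-1}\delta(b)$, where $\delta:B\to\H^1(U,\widetilde I)$ is the $R$-linear connecting map. Hence the image of $\delta'$ lies in the finitely generated $R$-module $B\delta(B)$. But $\H^1(U,\widetilde I)=\H^2_\m(I)$ is not finitely generated, since $\dim I=2$. Thus $\Pic U$ has a nonzero $R$-module as a subquotient, and is uncountable. This contradiction shows that $R$ is reduced.

Assume that $R$ is not a hypersurface, and let $(x,y)$ be a minimal reduction of $\m$. The artinian Gorenstein ring $R/(x,y)$ has embedding dimension at least two, so there exists $z\in\m^2\setminus(x,y)$. Let $Y$ be the blowup of $\m$, with open immersion $j:U\to Y$. Let $X\to Y$ be given by the integral closure of $\OO_Y$ in $j_*\OO_U$. Since $Y$ is reduced and excellent, its normalization $\overline Y$ is finite over $Y$, and $X$ lies between them. So $X$ is projective over $R$, it contains $U$ as the complement of a Cartier divisor, and its closed fiber $X_0$ has dimension one.

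The kernel of $\Pic X\to\Pic U$ is countable. Indeed, its elements come from Cartier divisors that are trivial on $U$. Such a divisor pulls back to an integral combination of the finitely many prime divisors of $\overline Y$ lying over $\m$. If this combination is zero, then each local equation $u$ satisfies $u^{\pm1}\in\OO_{\overline Y}\cap j_*\OO_U=\OO_X$, and the divisor is zero. It follows that $\Pic X$ is countable. Line bundles on the curve $X_0$ lift to its infinitesimal neighborhoods, because the obstructions lie in $\H^2$, and then to $X$ by Grothendieck's existence theorem. Hence $\Pic X_0$ is countable.

The scheme $X$ is covered by the two affine open sets lying over $\spec R[\m/x]$ and $\spec R[\m/y]$. As $z\in\m^2$, the function $z/xy$ is regular on their intersection. It defines a class in $\H^1(X,\OO_X)$, whose image in $\H^1(U,\OO_U)=R_{xy}/(R_x+R_y)$ is nonzero, since $x,y$ is a regular sequence and $z\notin(x,y)$. The two-term \v Cech complex and Nakayama's lemma now give
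$$
\H^1(X_0,\OO_{X_0})=\H^1(X,\OO_X)\otimes_Rk\ne0.
$$
The Picard scheme of a proper one-dimensional $k$-scheme is smooth with tangent space $\H^1(\OO)$, and for separably closed $k$ its $k$-points form the Picard group; see \cite[Sections 8.1, 8.2 and 8.4]{BLR}. A smooth scheme of positive dimension over an uncountable separably closed field has uncountably many rational points, being locally \'etale over an affine space. So $\Pic X_0$ is uncountable, a contradiction.
\end{proof}

Combining Theorem \ref{hyp} with \cite[Theorem B]{BGS} (see also \cite[Theorem 14.16]{LW}) gives the following.

\begin{cor}\label{hl}
Let $R$ be a complete Gorenstein local ring with an uncountable algebraically closed coefficient field of characteristic not two. If $R$ has countable $\cm$-representation type, then either it has finite $\cm$-representation type, or it is a hypersurface of type $(\A_\infty)$ or $(\D_\infty)$. In particular, the first alternative holds if $R$ has an isolated singularity.
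\end{cor}

\section{A sufficient condition for finite CM$_+$-representation type}\label{ser}

In this section we define serial objects, give a criterion for their existence, and describe $\T$ when one exists.

\begin{setup}\label{set2}
Let $R$ be complete and $t\in\m$. Put $\tau=[d-2]$. Let $\U\supseteq\T_0$ be the thick subcategory of $\T$ consisting of the objects whose nonfree locus meets $\mathrm V(t)$ at most in $\m$. For $X,Y\in\U$, the $R_t$-module $\Hom(X,Y)_t$ has finite length. The kernel of $\Hom(X,Y)\to\Hom(X,Y)_t$ is the largest submodule of finite length, and we call its elements \emph{torsion}. The image is denoted by $\hb(X,Y)$.

Let $\U_+$ be the class of indecomposable objects of $\U$ not in $\T_0$. For $X\in\U_+$, the torsion elements form a proper ideal of the local ring $\End(X)$. Hence a morphism between objects of $\U_+$ is an isomorphism if and only if it is so modulo torsion.
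\end{setup}

The following duality is due to Iyama and Wemyss \cite[Theorem 1.1]{IW} when $\dim\sing R\le1$. We give a proof in our setting.

\begin{lem}\label{dual}
There are isomorphisms
$$
\Hom(Y,\tau X)_t/\hb(Y,\tau X)\cong D\hb(X,Y),
$$
natural in $X,Y\in\U$.
\end{lem}

\begin{proof}
The objects $X_n=X\kos t^n\in\T_0$ form a direct system, through the maps $K(t^n)\to K(t^{n+1})$ which are $1$ in degree one and $t$ in degree zero. Put $L=\varinjlim\Hom(Y,\tau X_n)$. The exact sequences
$$
0\to\Hom(Y,\tau X)/t^n\Hom(Y,\tau X)\to\Hom(Y,\tau X_n)\to(0:_{\Hom(Y,\tau X[1])}t^n)\to0
$$
have transition maps $t$ on the left and inclusions on the right. So $L$ contains $\Hom(Y,\tau X)_t/\hb(Y,\tau X)$ with quotient of finite length. The exact sequences
$$
0\to\Hom(X,Y)/t^n\Hom(X,Y)\to\Hom(X_n[-1],Y)\to(0:_{\Hom(X[-1],Y)}t^n)\to0
$$
form an inverse system, with the natural surjections on the left and $t$ on the right. A fixed power of $t$ kills all the right-hand terms. Dualizing and using Theorem \ref{facts}(1), we get $L\cong D\Hom(X,Y)$. So $L$ also contains $D\hb(X,Y)$ with quotient of finite length. Both submodules are $t$-divisible, and therefore both equal $\bigcap_nt^nL$.
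\end{proof}

\begin{dfn}
(1) An object $X\in\U_+$ is \emph{serial} if $X[p]\cong X$ for some $p>0$, and there is a non-isomorphism $g:\tau X\to X$ with the following properties.
\begin{enumerate}[\rm(a)]
\item $g$ becomes invertible after inverting $t$.
\item For each $Y\in\U_+$, every non-isomorphism in $\hb(Y,X)$ belongs to $g\,\hb(Y,\tau X)$.
\end{enumerate}
We then put $g_n=g\circ\tau g\circ\cdots\circ\tau^{n-1}g:\tau^nX\to X$ and $g_0=1$. Shifts of serial objects are serial.

(2) An object $0\ne N\in\U$ is \emph{admissible} if $N[1]\cong N$ and $N$ has no nonzero summand in $\T_0$. For such $N$ we put
$$
\Lambda=\hb(N,N),\qquad Q=\Lambda_t,\qquad J=\operatorname{rad}\Lambda,\qquad\Gamma=\{w\in Q\mid wJ\subseteq\Lambda\}.
$$
\end{dfn}

The next lemma is modeled on the familiar alternative for a one-dimensional Gorenstein local ring \cite{Ba}: either the maximal ideal is principal, or its inverse is a ring.

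\begin{lem}\label{crit}
Let $N$ be admissible.
\begin{enumerate}[\rm(1)]
\item One has $J\Gamma\subseteq\Lambda$, $\ell_R(\Gamma/\Lambda)=\ell_R(\Lambda/J)$, and $J=\{h\in\Lambda\mid\Gamma h\subseteq\Lambda\}$.
\item If $J$ is a projective $\Lambda$-module, then $\Gamma J\not\subseteq J$.
\item If $\Gamma J\not\subseteq J$, then $N$ has a serial direct summand.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Since $\tau N\cong N$, Lemma \ref{dual} gives an isomorphism of bimodules $Q/\Lambda\cong D\Lambda$, where the left action is twisted by an automorphism of $\Lambda$. On either side, the part of $D\Lambda$ killed by $J$ is $D(\Lambda/J)$. So this submodule corresponds to $\Gamma/\Lambda$, and the three assertions follow.

(2) The ring $\Lambda$ is semiperfect and $J\supseteq t\Lambda\ne0$. Hence there is a $\Lambda$-linear map $J\to\Lambda$ whose image contains a nonzero idempotent. As $J_t=Q$, this map is left multiplication by an element of $Q$, which then lies in $\Gamma$.

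(3) Decompose $N$ into indecomposables and view elements of $Q$ as matrices. Then $J$ consists of the matrices in $\Lambda$ with no entry an isomorphism. By assumption, some entry $\sum_lw_{il}h_{lj}$ of a product of $(w_{il})\in\Gamma$ and $(h_{lj})\in J$ is an isomorphism. Each term of this sum lies in $\hb$, because $\Gamma$ and $J$ are $\Lambda$-bimodules. So one term is an isomorphism. Composing with its inverse, we obtain indecomposable summands $X,Z$ of $N$, a non-isomorphism $g\in\hb(Z,X)$, and $w\in\Hom(X,Z)_t$ such that $wg=1$ and
\begin{equation}\label{wh}
wh\in\hb(Y,Z)\quad\text{for every non-isomorphism }h\in\hb(Y,X),
\end{equation}
whenever $Y$ is an indecomposable summand of $N$.

Since $g$ is not a split monomorphism, $w\notin\hb(X,Z)$. By Lemma \ref{dual}, $w$ defines a nonzero element $\phi\in D\hb(\tau^{-1}Z,X)$. By naturality, for any $Y\in\U$ and $h\in\hb(Y,X)$ we have
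$$
wh\in\hb(Y,Z)\iff\phi(hb)=0\text{ for all }b\in\hb(\tau^{-1}Z,Y).
$$
Take $Y=\tau^{-1}Z$, which is a summand of $N$, and $b=1$. Then \eqref{wh} shows that $\phi$ kills all non-isomorphisms. As $\phi\ne0$, we get $Z\cong\tau X$. It also follows that \eqref{wh} holds for \emph{all} $Y\in\U_+$, since $hb$ is a non-isomorphism whenever $h$ is.

The map $\Hom(N,Z)_t\to\Hom(N,X)_t$ induced by $g$ is injective. Both sides have the same length, because $Z\cong\tau X$ and $N\cong\tau N$. Hence the map is bijective, and $gw=1$. Now each $h$ as in \eqref{wh} equals $g(wh)$. Finally, $[1]$ permutes the finitely many indecomposable summands of $N$. Thus $X$ is serial.
\end{proof}

\begin{lem}\label{pow}
Let $X$ be serial, $Y\in\U_+$ and $0\ne h\in\hb(Y,X)$. Then $h=g_nu$ for some $n\ge0$ and some isomorphism $u:Y\to\tau^nX$.
\end{lem}

\begin{proof}
Otherwise, repeated use of (b) shows that $h$ factors through every $g_n$. As $\tau^pX\cong X$, this gives $h\in\rr^m\hb(Y,X)$ for all $m$, where $\rr$ is the radical of $\hb(X,X)$. Some power of $\rr$ lies in $\m\,\hb(X,X)$, so $h=0$ by Krull's intersection theorem.
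\end{proof}

We come to the key result of the paper.

\begin{thm}\label{str}
In Setup \ref{set2}, suppose that there is a serial object $X$. Then the following hold.
\begin{enumerate}[\rm(1)]
\item $R$ is a hypersurface.
\item Every object of $\T$ is the cone of a morphism in $\add(X\oplus X[1])$. It is a finite direct sum of copies of $X$, $X[1]$, $C_n$ and $C_n[1]$ with $n\ge1$, where $C_n\in\T_0$ is the cone of $g_n$.
\item A composite of nonzero morphisms between shifts of $X$ is nonzero. The nonzero submodules of the $\End(X\oplus X[1])$-module $\Hom(X\oplus X[1],X)$ are the terms of its radical series.
\end{enumerate}
In particular, $R$ has finite $\cmp$-representation type and countable $\cm$-representation type.
\end{thm}

\begin{proof}
Let $X[p]\cong X$ and put $N=\bigoplus_{i=0}^{p-1}X[i]$, an admissible object. We proceed through four claims.

\begin{claim}\label{c1}
Every torsion endomorphism $h$ of $N$ is zero.
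\end{claim}

Take a triangle $N\xrightarrow{h}N\to C\to N[1]$. Since $h$ vanishes after inverting $t$, we have $\ell\Hom(C,N)_t=2\ell\Hom(N,N)_t$. By Lemma \ref{pow}, an indecomposable summand $Y$ of $C$ with $\Hom(Y,N)_t\ne0$ is a shift of $X$. The positive number $\ell\Hom(X[i],N)_t$ does not depend on $i$. Hence exactly $2p$ of the indecomposable summands of $C$, counted with multiplicity, are shifts of $X$.

Now fix $n$ and put $A=N\kos t^n$. As $A[1]\cong A$, the finite number $\ell\Hom(X[i],A)$ does not depend on $i$ either. Therefore $\ell\Hom(C,A)\ge2\ell\Hom(N,A)$. In the exact sequence
$$
\Hom(N[1],A)\to\Hom(C,A)\to\Hom(N,A)\xrightarrow{h^*}\Hom(N,A),
$$
this forces $h^*=0$. Evaluating at the canonical morphism $N\to A$, we find $h\in t^n\End(N)$. This holds for all $n$, so $h=0$, and the claim is proved.

Thus $\Lambda=\End(N)$. Consider the functor $H=\Hom(N,-)$ from $\T$ to finitely generated $\Lambda$-modules. By Lemma \ref{pow} and Claim \ref{c1}, a nonzero morphism $h$ between shifts of $X$ is invertible after inverting $t$, and $H(h)$ is injective. The same lemma shows that the nonzero submodules of $H(X)$ are the modules $g_nH(\tau^nX)$. They form a strictly decreasing chain and are projective. The same holds for each shift of $X$. Hence every submodule of a finitely generated projective $\Lambda$-module is projective.

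\begin{claim}\label{c2}
For each $Z\in\T$ there are triangles
$$
N_1\xrightarrow{a}N_0\to C\to N_1[1],\qquad C\to Z\to Z'\to C[1]
$$
such that $N_0,N_1\in\add N$, the map $H(N_0)\to H(C)$ is surjective, and $H(Z')=0$.
\end{claim}

Choose a projective resolution $0\to H(N_1)\to H(N_0)\to H(Z)\to0$ with $N_i\in\add N$. It comes from morphisms $a:N_1\to N_0$ and $b:N_0\to Z$ with $ba=0$. Let $C$ be the cone of $a$. As $N[1]\cong N$, the map $H(a[1])$ is injective too, so $H(C)$ is the cokernel of $H(a)$. An extension $c:C\to Z$ of $b$ therefore induces isomorphisms $H(c[i])$ for all $i$. Its cone $Z'$ is as claimed.

\begin{claim}\label{c3}
The ring $R$ is a hypersurface.
\end{claim}

Apply Claim \ref{c2} to $Z=k$. The module $H(C)\cong H(k)$ is nonzero and has finite length. The first triangle then shows that $0\ne C\in\T_0$, that $\dim_k\Hom(C,k[n])$ is bounded in $n$, and that $\Hom(C,Z'[n])=0$ for all $n$. The second triangle gives $Z'\in\T_0$, and so $\Hom(Z',C[1])=0$ by Theorem \ref{facts}(1). Hence $C$ is a direct summand of $k$.

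It follows that $\bigoplus_{n>d}\Hom(C,k[n])$ is isomorphic to a nonzero graded left ideal of $\E$ whose components have bounded dimension. By Theorem \ref{facts}(3), a nonzero homogeneous element of this ideal generates a free $\E'$-module. So the components of $\E'$ have bounded dimension, and $\dim_k\pi^2\le1$. This proves the claim. (The last step is an instance of the extremality results of Avramov \cite{Av1}.)

By Theorem \ref{facts}(2), we now have $Z'=0$ in Claim \ref{c2} for every $Z$. Also $X[2]\cong X$. We have thus proved (1), (3) and the first sentence of (2). Note that $C_n\in\T_0$, because $g_n$ is invertible after inverting $t$. The rest of (2) follows from Lemma \ref{pow} and the last claim.

\begin{claim}
Every morphism in $\add N$ can be brought to diagonal form by automorphisms of its source and target.
\end{claim}

For a nonzero morphism $h$ between shifts of $X$, let $\ord h$ be the length of the $\Lambda$-module $\operatorname{Coker}H(h)$. This is additive under composition. Let $h,h'$ be two such morphisms with $\ord h\le\ord h'$. If they have the same target, then $h'=hv$ for some $v$, as the submodules of $H(X[i])$ form a chain. Suppose that they have the same source. For large $m$ there is a morphism $h''$ with $h''h=t^mh'$. Then $\ord h''\ge\ord(t^m\cdot1)$, where $1$ is the identity of the target of $h'$. By the first case $h''=t^mv$ for some $v$, and so $h'=vh$. Consequently, in any matrix of morphisms between shifts of $X$, a nonzero entry of least order can be used to clear its row and its column. The claim follows by induction.
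\end{proof}

\section{Finite CM$_+$-representation type and countable representation type}\label{equ}

We now construct serial objects from each of the two conditions in Conjecture \ref{conj}. In the first construction $R$ need not be complete.

\begin{prop}\label{exist}
Suppose that $R$ has a non-isolated singularity and finite $\cmp$-representation type. Then $\T(\widehat R)$ contains a serial object, for a suitable $t\in\m$.
\end{prop}

\begin{proof}
By \cite[Theorem 4.2 and Corollary 4.3]{KLT}, $\sing R$ is a finite closed set of dimension one. Choose $t\in\m$ outside its nonmaximal primes, and apply Setup \ref{set2} to $\widehat R$ and $t$. Let $\C$ consist of the direct summands of the objects $\widehat Y$ with $Y\in\T(R)$. Then $\T_0\subseteq\C\subseteq\U$ by Lemma \ref{asc}(1) and the choice of $t$. Completion does not change the largest submodule of finite length, so every torsion morphism $\widehat Y\to\widehat Z$ is defined over $R$. Extending morphisms between summands by zero, we see that $\C$ is closed under cones of torsion morphisms.

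By hypothesis, $\C\cap\U_+$ has finitely many isomorphism classes, and at least one. The direct sum $N$ of a set of representatives is admissible. By Lemma \ref{crit} it suffices to show that $J$ is projective.

Let $w_1,\dots,w_r$ generate $\Gamma$ as an $\widehat R$-module. Write the column $(w_i)$ as $a/t^n$ with $a:N\to N^{\oplus r}$, and choose $c\ge1$ such that $t^c$ kills the torsion of $\End(N)$. Let $b$ be the composite
$$
N\xrightarrow{t^ca}N^{\oplus r}\to A:=N^{\oplus r}\kos t^{n+c}.
$$
For $h\in\End(N)$ with image $\overline h\in\Lambda$, we have
$$
bh=0\iff t^cah\in t^{n+c}\Hom(N,N^{\oplus r})\iff w_i\overline h\in\Lambda\text{ for all }i\iff\overline h\in J,
$$
the last step by Lemma \ref{crit}(1). Take a triangle $E\to N\xrightarrow{b}A\to E[1]$. The induced map $\hb(N,E)\to\Lambda$ has image $J$, and it is injective since $A\in\T_0$. As $b$ is torsion, $E\in\C$. So $E$ is the direct sum of an object of $\add N$ and an object of $\T_0$, and $J\cong\hb(N,E)$ is projective.
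\end{proof}

\begin{thm}\label{fin}
Suppose that $R$ has a non-isolated singularity and finite $\cmp$-representation type. Then $R$ is a hypersurface of countable $\cm$-representation type. Moreover, $\cmp(\widehat R)$ contains at most two indecomposable modules up to isomorphism, and $\dim\cm(\widehat R)\le1$.
\end{thm}

\begin{proof}
Apply Proposition \ref{exist} and Theorem \ref{str}. Countable $\cm$-representation type descends from $\widehat R$, since finitely generated modules with isomorphic completions are isomorphic. For a hypersurface, $\dim\cm(\widehat R)$ equals the Rouquier dimension of $\T(\widehat R)$ by \cite[Proposition 3.5]{DT}, and this is at most one by Theorem \ref{str}(2).
\end{proof}

For the converse we count double cosets in a pair of artinian rings, in the spirit of the theory of one-dimensional rings of finite type \cite[Chapters 3 and 4]{LW}.

\begin{thm}\label{main}
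Let $R$ be complete, with a non-isolated singularity and uncountable residue field. The following are equivalent.
\begin{enumerate}[\rm(1)]
\item $R$ has finite $\cmp$-representation type.
\item $R$ has countable $\cm$-representation type.
\item $R$ has countable $\cmz$-representation type.
\end{enumerate}
\end{thm}

\begin{proof}
Theorem \ref{fin} gives $(1)\Rightarrow(2)$, and $(2)\Rightarrow(3)$ is trivial. Assume (3). By Theorem \ref{hyp}, $R$ is a hypersurface. Choose $\p\in\sing R$ with $\dim R/\p=1$, and $t\in\m\setminus\p$. Then $R/\p$ lies in $\U$ but not in $\T_0$, so it has a summand $Y\in\U_+$. The object $N=Y\oplus Y[1]$ is admissible. By Lemma \ref{crit}(3) and Theorem \ref{str}, it suffices to show $\Gamma J\not\subseteq J$.

Suppose that $\Gamma J\subseteq J$. Then $\Gamma$ is a subring of $Q$. By Lemma \ref{crit}(1), $J\Gamma$ is an ideal of $\Lambda$. Its square lies in $J\cdot J\Gamma\subseteq J$, so $J\Gamma\subseteq J$. Thus $J$ is an ideal of $\Gamma$ containing $\m\Gamma$. It lies in the radical of $\Gamma$, as $1+J$ consists of units. We obtain finite-dimensional $k$-algebras
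$$
0\ne B=\Lambda/J\ \subseteq\ B'=\Gamma/J,\qquad\dim_kB'=2\dim_kB.
$$
For $u\in B'$, the bilinear map $B\times B\to B'$, $(a,b)\mapsto aub$, is invariant under $(a,b)\mapsto(\lambda a,\lambda^{-1}b)$. Over $\overline k$ its image therefore has dimension less than $2\dim_kB$, so the double coset $B^\times uB^\times$ is thin. The set of nonunits of $B'$ is thin as well. Since units of $B'$ lift to $\Gamma$, Lemma \ref{thin} shows that $\Lambda^\times\backslash\Gamma^\times/\Lambda^\times$ is uncountable.

Choose $c\ge1$ such that $t^c$ kills the torsion of $\End(N)\cong\Hom(N,N[1])$. Given $u\in\Gamma^\times$, lift $tu\in J$ to $\psi\in\End(N)$, and take a triangle
$$
N\xrightarrow{t^c\psi}N\xrightarrow{\rho}C_u\xrightarrow{\partial}N[1].
$$
Then $C_u\in\T_0$, as $\psi$ is invertible in $Q$. We claim that
\begin{equation}\label{rec}
t^c\Hom(N,C_u)\cong\Lambda/tu\Lambda\quad\text{as $\End(N)$-modules}.
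\end{equation}
Let $\partial_0:N\kos t^c\to N[1]$ be the canonical morphism. The pair $(1,\psi)$ extends to a morphism of triangles, which gives $\iota:N\kos t^c\to C_u$ with $\partial\iota=\partial_0$. For any $\alpha:N\to C_u$, the morphism $\partial\alpha$ is torsion, hence killed by $t^c$. So $\partial\alpha=\partial_0\beta$ for some $\beta:N\to N\kos t^c$. Then $\alpha-\iota\beta\in\rho\End(N)$ and $t^c\beta=0$. Therefore
$$
t^c\Hom(N,C_u)=\rho\,t^c\End(N)\cong t^c\End(N)/t^c\psi\End(N).
$$
Multiplication by $t^c$ identifies $\Lambda$ with $t^c\End(N)$, and \eqref{rec} follows.

If $C_u\cong C_v$, then $\Lambda/tu\Lambda\cong\Lambda/tv\Lambda$. This isomorphism lifts to the projective covers, giving $a\in\Lambda^\times$ with $au\Lambda=v\Lambda$. Hence $v\in\Lambda^\times u\Lambda^\times$. We conclude that $\T_0$ has uncountably many isomorphism classes of objects, contrary to (3).
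\end{proof}

The example below shows that Conjecture \ref{conj} fails over every countable field.

\begin{ex}\label{cex}
Let $k$ be countable and $R=k[\![x,y]\!]/(x^3)$. By \cite[Theorem 6.1]{KLT}, $R$ has infinite $\cmp$-representation type. Let $M\in\cm(R)$. Since $R_y=k(\!(y)\!)[x]/(x^3)$, we have $M_y\cong L_y$ for a finite direct sum $L$ of modules $R/(x^i)$. Hence $M$ is isomorphic to a submodule of $L$ containing $\m^nL$ for some $n$. The countable noetherian module $L/\m^nL$ has only countably many submodules. Thus $R$ has countable $\cm$-representation type.
\end{ex}

\section{The hypersurfaces of finite CM$_+$-representation type}\label{cla}

It remains to read off the equation of $R$ from Theorem \ref{str}. The \emph{radical} of a quadratic form $q$ over $k$ is the space of vectors $v$ with $q(v+w)=q(w)$ for all $w$. We call $q$ \emph{nondegenerate} if its radical is zero.

\begin{thm}\label{class}
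Let $R$ be complete with a non-isolated singularity, and assume that $k$ is perfect or $\operatorname{char}k\ne2$. Then $R$ has finite $\cmp$-representation type if and only if
$$
\textstyle R\cong S/\bigl(\sum_{1\le i\le j\le d}a_{ij}x_ix_j\bigr),
$$
where $(S,\n)$ is a complete regular local ring with regular system of parameters $x_0,\dots,x_d$, the $a_{ij}$ lie in $S$, and the form $\overline q=\sum\overline{a_{ij}}T_iT_j$ over $k$ satisfies one of the following.
\begin{enumerate}
\item[$(\A_\infty)$] $\overline q$ is a nondegenerate form in $T_1,\dots,T_d$.
\item[$(\D_\infty)$] $\overline q$ is a nondegenerate form in $T_2,\dots,T_d$ alone, and $a_{11}=x_0$.
\end{enumerate}
\end{thm}

When $\operatorname{char}k\ne2$, completing squares gives the diagonal equations of the introduction.

\begin{setup}
For the rest of the section, $k$ is as in the theorem, and $R=S/(f)$ with $(S,\n)$ complete regular and $0\ne f\in\n^2$. We view objects of $\T$ as matrix factorizations, and ``graded'' means $\mathbb Z/2$-graded. We write $\Hom^*(Y,Z)=\Hom(Y,Z)\oplus\Hom(Y,Z[1])$, which is the cohomology of the complex $\Hom_S(Y,Z)$. Graded $\End^*(Y)$-modules are the same as $\End(Y\oplus Y[1])$-modules.
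\end{setup}

We need two lemmas on Clifford algebras. The first is well known; compare \cite{BEH,Dy}.

\begin{lem}\label{kos}
Let $x_1,\dots,x_r$ be an $S$-regular sequence, $\overline S=S/(x_1,\dots,x_r)$, and $f=q(x_1,\dots,x_r)$ for a quadratic form $q=\sum_{i,j}a_{ij}T_iT_j$ over $S$. There is $F\in\T$ such that $\Hom^*(Y,F)\cong\H^*(\Hom_S(Y,\overline S))$ naturally in $Y$, and $\End^*(F)$ is the Clifford algebra $\Cl_{\overline S}(-q)$.
\end{lem}

\begin{proof}
Let $F=\bigwedge S^{\oplus r}$. Let $\theta_i$ be the multiplications by the basis vectors, and $\iota_i$ the dual contractions. The operator $\delta=\sum_ix_i(\iota_i+\sum_ja_{ij}\theta_j)$ has square $f$. Let $\epsilon:F\to\overline S$ be the augmentation. The complex $\Hom_S(Y,\operatorname{Ker}\epsilon)$ is acyclic: the Koszul differential $\sum x_i\iota_i$ is exact on $\operatorname{Ker}\epsilon$, so subtracting a boundary from a cycle raises its lowest exterior degree. Thus $\epsilon$ induces the first isomorphism. In particular, $\End^*(F)\cong\Hom_S(F,\overline S)$.

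The odd operators $e_i=\iota_i-\sum_ja_{ji}\theta_j$ anticommute with $\delta$ and satisfy $(\sum v_ie_i)^2=-q(v)$. For $i_1<\cdots<i_m$, the map $\epsilon e_{i_1}\cdots e_{i_m}$ equals $\epsilon\iota_{i_1}\cdots\iota_{i_m}$ plus terms with fewer contractions. So these maps form a basis of $\Hom_S(F,\overline S)$, which proves the second assertion.
\end{proof}

\begin{lem}\label{clif}
Let $q$ be a quadratic form over $k$ with radical $W$.
\begin{enumerate}[\rm(1)]
\item If $W=0$, then $\Cl(q)$ is graded simple.
\item Let $\mathfrak a$ be a graded ideal of $\Cl(q)$ such that $\mathfrak a^2=0$ and the graded ideals of $\Cl(q)/\mathfrak a$ form a chain. Then $\dim_kW\le2$, and the even central elements of $\Cl(q)/\mathfrak a$ form a space of dimension at most two.
\end{enumerate}
\end{lem}

\begin{proof}
By the assumption on $k$, either $q=q'\perp0_W$, or $\operatorname{char}k=2$ and $q=q'\perp T^2\perp0_W$, where $q'$ has nonsingular polar form. The algebra $\Cl(q')$ is central simple in the graded sense; see \cite[Chapter IV]{Kn}. In the first case, $\Cl(q)$ is the graded tensor product of $\Cl(q')$ and $E=\bigwedge W$. In the second case, $\Cl(q)=\Cl(q')\otimes E\otimes k[e]$, where $e$ is odd and central with $e^2=1$, and $E=\bigwedge(eW)$ is even. In both cases, the graded ideals of $\Cl(q)$ correspond by extension to the graded ideals $I$ of $E$, and the even central elements of $\Cl(q)/I\Cl(q)$ lie in $E/I$. This gives (1).

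For (2), let $I$ correspond to $\mathfrak a$, and let $E_+$ be the maximal ideal of $E$. The image of $I$ in $E_+/E_+^2\cong W$ has dimension at most one because $I^2=0$. It has codimension at most one by the chain condition. Hence $\dim_kW\le2$, and $E/I$ is generated by at most one element, of square zero.
\end{proof}

The main point is that the singular locus is a regular curve.

\begin{prop}\label{curve}
Suppose that $\T$ contains a serial object $X$. Then there is $\p\in\sing R$ such that $R/\p$ is a discrete valuation ring. Moreover, the quadratic form $f_2\in\n^2/\n^3$ defined by $f$ has radical of dimension at most two.
\end{prop}

\begin{proof}
Put $A=\End^*(X)$. By Theorem \ref{str}(3), a product of nonzero homogeneous elements of $A$ is nonzero, and the graded right ideals of $A$ form a chain. So $\p=\operatorname{ann}_RA$ is prime and $A$ is torsion-free over $R/\p$. As $X\in\U_+$, we have $\p\in\sing R$ and $\dim R/\p=1$. Put $V=A\cap\kappa(\p)$, the intersection being taken in $A_\p$. The chain condition shows that $V$ is a valuation ring. It is finite over $R/\p$, hence a discrete valuation ring. Thus $A$ is free over $V$, say of rank $r$. Put $e=\dim_kV/\m V$. We shall show $e=1$, which gives $V=R/\p$ by Nakayama's lemma.

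Choose a regular system of parameters $y_0,\dots,y_d$ of $S$ with $\m V=y_0V$, and let $K$ be its Koszul complex. Each $y_i$ is a multiple of $y_0$ in $\End(X)$, so it acts as zero on $X\kos y_0$. Hence $X\otimes_SK$ is a direct sum of $2^d$ shifts of $X\kos y_0$. It follows that $\Hom^*(X,X\otimes_SK)$ is a direct sum of $2^d$ shifts of $A/\m A$. On the other hand, take the factorization $X$ to have all its entries in $\n$, and let $\beta$ be its total rank over $S$. As $K$ is a finite free resolution of $k$, there is an isomorphism of graded $A$-modules
\begin{equation}\label{red}
\Hom^*(X,X\otimes_SK)\cong\Hom_S(X,X\otimes_Sk).
\end{equation}
Comparing dimensions gives $\beta^2=2^dre$.

Let $\PP$ be the preimage of $\p$ in $S$, and repeat this computation over the $d$-dimensional regular local ring $S_\PP$. Since $\PP$ kills $A$, the tensor product of $X_\PP$ with the Koszul complex of $S_\PP$ is a sum of $2^d$ shifts of $X_\PP$. We get $\beta'^2=2^dr$, where $\beta'$ is the rank of $X_\PP$ after removing its contractible part. So $e=(\beta/\beta')^2$ is a square.

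Apply Lemma \ref{kos} to $y_0,\dots,y_d$. We obtain $F$ with $\End^*(F)=\Cl_k(-f_2)$ and $P:=\Hom^*(X,F)\cong\Hom_S(X,k)$. The right-hand side of \eqref{red} is a sum of shifts of $P$, so $P$ is a graded progenerator over $A/\m A$. By Morita theory, the graded ideals of $\End_A^*(P)$ form a chain, and $V/\m V$ embeds in the even part of its center.

The natural map $\End^*(F)\to\End_A^*(P)$ is surjective with kernel of square zero. To see this, use the triangle $N_1\xrightarrow{a}N_0\xrightarrow{b}F\to N_1[1]$ given by Claim \ref{c2} in the proof of Theorem \ref{str}, where $b$ induces a surjection onto $P$. A homogeneous endomorphism of $P$, composed with this surjection, is induced by some $b':N_0\to F[i]$ with $b'a=0$, and $b'$ extends to $F$. This proves surjectivity. A homogeneous element of the kernel kills all morphisms from $\add(X\oplus X[1])$. In particular it factors through $N_1[1]$, so the product of two such elements is zero.

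Lemma \ref{clif}(2) now gives the assertion on $f_2$, as well as $e\le2$. Being a square, $e$ equals one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{class}]
Suppose that $f=q(x_1,\dots,x_d)$ with $q=\sum_{i\le j}a_{ij}T_iT_j$, where $x_0,\dots,x_d$ is a regular system of parameters of $S$. Put $V=S/(x_1,\dots,x_d)$. Lemma \ref{kos} provides $F$ such that $B=\End^*(F)$ is the Clifford algebra over $V$ on $e_1,\dots,e_d$, with
$$
e_i^2=-a_{ii},\qquad e_ie_j+e_je_i=-a_{ij}\quad(i<j).
$$
As $B$ is free over $V$, the object $N=F\oplus F[1]$ is admissible for $t=x_0$. We use this construction in both directions.

Assume $(\A_\infty)$ or $(\D_\infty)$, and put $\gamma=x_0$ or $\gamma=e_1$, respectively. In the second case $a_{1j}\in x_0V=e_1^2V$ for all $j$. So in both cases $\gamma$ is a nonzerodivisor with $\gamma B=B\gamma$ and $\gamma^2\in x_0B$. The quotient $B/\gamma B$ is the Clifford algebra of a nondegenerate form over $k$, which is graded simple by Lemma \ref{clif}(1). Thus the graded radical of $B$ is the graded projective module $\gamma B$. Equivalently, the radical of $\End(N)$ is projective. By Lemma \ref{crit} and Theorem \ref{str}, $R$ has finite $\cmp$-representation type.

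Conversely, let $R$ have finite $\cmp$-representation type. By Proposition \ref{exist} and Theorem \ref{str}, there is a serial object $X$, and $R=S/(f)$ is a hypersurface. Let $\p$ be as in Proposition \ref{curve}. Its preimage in $S$ is $\PP=(x_1,\dots,x_d)$ for some regular system of parameters $x_0,\dots,x_d$. Since $R_\p$ is singular, $f\in\PP^{(2)}=\PP^2$. So $f=q(x_1,\dots,x_d)$ as above. The form $f_2$ is $\overline q$ regarded as a form in one more variable. Hence the radical of $\overline q$ has dimension at most one. If it is zero, then $(\A_\infty)$ holds.

Otherwise, after a linear change of $x_1,\dots,x_d$, we have $a_{1j}\in\n$ for all $j$, and $\overline q$ is nondegenerate in $T_2,\dots,T_d$. Then $\rr=e_1B+x_0B$ is a two-sided ideal with graded simple quotient, and
$$
\rr^2\subseteq a_{11}B+x_0\rr\subseteq x_0B.
$$
In particular, $\rr$ is the graded radical of $B$, and $1+\rr$ consists of units. Since $F$ has no nonzero summand in $\T_0$, it is a sum of shifts of $X$. So $B$ is a graded matrix ring over $\End^*(X)$, and by Theorem \ref{str}(3) its nonzero graded ideals are the powers of $\rr$. As $e_1\notin x_0B$, we get $x_0\in\rr^2$. Thus $x_0(1-b)\in a_{11}B$ for some $b\in\rr$, and $x_0\in a_{11}B\cap V=a_{11}V$. Therefore $a_{11},x_1,\dots,x_d$ is a regular system of parameters of $S$. Replacing $x_0$ by $a_{11}$, we obtain $(\D_\infty)$.
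\end{proof}

\end{document}
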